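\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\setlist[enumerate,1]{label=(\arabic*)}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\h}{\mathfrak h}
\newcommand{\fa}{\mathfrak a}
\newcommand{\bW}{\mathbf W}
\newcommand{\bT}{\mathbf T}
\newcommand{\sW}{\mathsf W}
\newcommand{\bl}{{\boldsymbol\lambda}}
\newcommand{\Y}{\mathcal Y}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\qdim}{\operatorname{qdim}}
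\newcommand{\FP}{\operatorname{FPdim}}
\newcommand{\hgt}{\operatorname{ht}}
\title{Near-group fusion categories of unbounded multiplicity\\ from vertex operator algebras of Ree type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Near-group fusion categories with $\rho^{\otimes2}=\bigoplus_{g\in G}g\oplus m|G|\rho$ are now known in infinite families for $m=1$. The literature contains one such fusion ring with $m=2$ that is realised, and none with $m\ge3$. We prove that $m$ is unbounded: for infinitely many odd integers $a$ there is a near-group category with
\[
|G|=3a^2-4,\qquad m=|G|+3 .
\]
These categories are analogues of the Ree groups ${}^2G_2(q)$, with $q$ replaced by a real quadratic unit. We embed a cycle of principal $\mathcal W$-algebras of type $G_2$, of odd length and at irrational levels, in a lattice vertex algebra $U$. Between the two lies a strongly rational vertex operator algebra $V$, and the near-group category is the category of $U$-modules in $\mathrm{Rep}\,V$. It has a pseudo-unitary Galois conjugate. No step is computer-assisted.
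\end{abstract}

\tableofcontents

\section{Introduction}

A fusion category is a \emph{near-group} category of type $G+n$ if its simple objects are the elements of a finite group $G$ and one further object $\rho$, with $\rho^{\otimes2}=\bigoplus_gg\oplus n\rho$. We consider the case $n=m|G|$ and call $m$ the \emph{multiplicity}. For $m=1$, Izumi~\cite{Iz01} and Evans--Gannon~\cite{EG14} found examples for small groups. Radchenko--Wheeler~\cite{RW} then obtained them for every abelian group with two generators, using quantum dilogarithms at real quadratic points. The centres of their categories are described by Garoufalidis--Radchenko--Wheeler~\cite{GRW}, and the related Haagerup--Izumi categories of odd cyclic groups are constructed in~\cite{HuangTC,GSY}. For $m=2$ the ring $\Z_3+6$ is realised~\cite{Iz17}, and Grossman--Izumi~\cite{GI} give candidate modular data for other groups. We know of no example in the literature with $m\ge3$, even a conjectural one.

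Evans~\cite{Evans} reached the near-group $\Z_9+9$ from conformal field theory. He showed that an extension $V_{11}$ of the Virasoro algebra is strongly rational and has an extension with two simple summands, whose modules in $\mathrm{Rep}\,V_{11}$ have these fusion rules. He also proposed gluing Virasoro algebras around a cycle~\cite[\S6]{Evans}, following Creutzig--Gaiotto~\cite{CG}.

We glue $\mathcal W$-algebras of type $G_2$. Feigin--Frenkel duality exchanges long and short roots, so passing around a cycle of odd length induces the outer automorphism of the Weyl group. Only $\pm1$ are fixed by it. The resulting category therefore has a single non-invertible simple object, as in type $A_1$, but of much larger dimension.

Fix an odd integer $r\ge5$ and integers $a_1,\dots,a_r\ge2$. Define $a$, $\varepsilon>1$ and $N$ by
\begin{equation}\label{eq:a}
\sqrt3\,a=\varepsilon+\varepsilon^{-1}=\operatorname{tr}\prod_{j=1}^r\begin{pmatrix}\sqrt3\,a_j&-1\\1&0\end{pmatrix},\qquad N=3a^2-4 .
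\end{equation}
The trace is an odd polynomial in the $\sqrt3\,a_j$, so $a$ is an integer.

\begin{theorem}\label{thm:main}
If $a$ is odd, there are an abelian group $G$ of order $N$ and a spherical fusion category $\cN$ over $\C$ with the near-group fusion rules
\[
\rho^{\otimes2}=\bigoplus_{g\in G}g\ \oplus\ (N+3)N\,\rho .
\]
A Galois conjugate of $\cN$ is pseudo-unitary.
\end{theorem}

The sequence $(2,2,2,2,x)$ gives $a=109x-40$. So each odd $x\ge3$ gives an example, and the multiplicity is unbounded. The theorem is proved in the following stages.

\begin{enumerate}[label=(\Alph*)]
\item \textbf{The embedding} (\S\ref{sec:emb}). There is an even lattice $\Lambda$ of rank $2r$ and determinant $N$ whose vertex algebra $U$ contains a product $\bW$ of $r$ $\mathcal W$-algebras of type $G_2$, with the same $L_0$ and $L_{-1}$.
\item \textbf{The algebra} (\S\S\ref{sec:alg}--\ref{sec:c2}). There is a simple $C_2$-cofinite vertex operator algebra $V$ with $\bW\subset V\subset U$, of central charge $194r-168\sum_ja_j$.
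\item \textbf{Rationality and the near-group} (\S\ref{sec:rat}). For $a$ odd, $V$ is strongly rational and $U=V\oplus M$ with $M$ simple. The category $\cN=(\mathrm{Rep}\,V)_U$ satisfies Theorem~\ref{thm:main} with $G=\Lambda^*/\Lambda$, and
\[
\mathcal Z(\cN)\simeq\mathrm{Rep}\,V\boxtimes(\mathrm{Rep}\,U)^{\rm rev}.
\]
\end{enumerate}

\paragraph{Relation to earlier work.} The passage from an extension $V\oplus M$ to a near-group is that of~\cite{Evans}. There both the rationality of $V$ and the extension are established by computer. Here we start from $U$ and find $V$ inside it. Our deformed conformal vectors resemble the Urod conformal vector of Bershtein--Feigin--Litvinov~\cite{BFL}, and their first-order terms resemble those of Frenkel--Styrkas~\cite{FS}. The proof of simplicity adapts an idea of Neshveyev--Tuset~\cite{NT2}. For simply-laced types, Creutzig--Dhillon--Nakatsuka~\cite{CDN} determine the Kazhdan--Lusztig tensor category of the $\mathcal W$-algebra at irrational level. We prove the part needed for $G_2$. We also use McRae's recent rigidity theorem~\cite{Mc26}.

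\paragraph{Physical origin.} The matrices in~\eqref{eq:a} lie in the Hecke group that acts by S-duality on $G_2$ gauge theory~\cite{AKS}. With $q=\varepsilon^2$ we find $\FP U=q^3+1$, the degree of the doubly transitive action of ${}^2G_2(q)$. The lattices in the character of $V$ have covolumes $\varepsilon^{-1}(q\pm1)$ and $\varepsilon^{-1}(q\pm\sqrt{3q}+1)$, matching the four maximal tori of that group. This analogy suggested the result and plays no part in the proofs.

\paragraph{A conjecture for short cycles} (\S\ref{sec:conj}). We do not treat $r=1,3$, and we do not prove that the pseudo-unitary conjugate is unitary.

\section{Notation}\label{sec:not}

\subsection{The root system}
Let $\mathfrak g$ be of type $G_2$ and let $\h$ be the real plane spanned by its roots, with $|\alpha_1|^2=2$ and $|\alpha_2|^2=6$. The root lattice $Q$ equals the weight lattice and has covolume $\sqrt3$. Write $P_+$ for the dominant weights, $\varpi_i$ for the fundamental weights, $\varrho=\varpi_1+\varpi_2$, $\sW$ for the Weyl group and $E_\lambda$ for the simple $\mathfrak g$-modules.

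Define $\sigma\alpha_1=\alpha_2/3$ and $\sigma\alpha_2=\alpha_1$. Then $s=\sqrt3\,\sigma$ is the reflection in the bisector of the dominant chamber. It normalises $\sW$, and its centraliser in $\sW$ is $\{\pm1\}$. We have $(\alpha_i,\sigma\varrho)=1$. The integer $(\alpha_i,\sigma\alpha_{i'})$ is $2$ for $i\ne i'$ and negative for $i=i'$.

\subsection{The $\mathcal W$-algebra}
Let $t>0$ be irrational, and put $A=\sqrt t$, $B=-\sigma/\sqrt t$ and $t'=1/(3t)$. For $\nu,\nu'\in Q\otimes\Q$, the vector $A\nu+B\nu'$ determines $\nu$ and $\nu'$. Let $\pi_P$, $P\in\h$, be the Fock modules of the Heisenberg algebra $\pi_0$, with top vectors $e^P$. Choose the conformal vector $\omega$ for which $e^P$ has weight $h(P)=\frac12|P|^2-(P,A\varrho+B\varrho)$. Its central charge is $194-168(t+t')$, and
\begin{equation}\label{eq:h}
h(A\nu)=\tfrac t2(\nu,\nu-2\varrho)+\hgt\nu,\qquad h(B\nu)=\tfrac{t'}2(\nu,\nu-2\varrho)+\hgt\nu .
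\end{equation}

Let $\Omega$ be the Casimir tensor for our inner product. By \emph{parameter $t$} we mean the level of $\hat{\mathfrak g}$ with Knizhnik--Zamolodchikov connection $d-t\Omega\,dz/z$. Let $W_t\subset\pi_0$ be the principal $\mathcal W$-algebra at this level. It is freely generated in weights $2$ and $6$.

For a vertex superalgebra $\mathcal V$ put $R_{\mathcal V}=\mathcal V/C_2(\mathcal V)$. Given a character $\phi$ of this algebra and a $\mathcal V$-module $M$, let $M_\phi$ be the quotient of $M$ by all $b_{(-p)}u-\delta_{p,1}\phi(b)u$ with $p\ge1$. If $\mathcal V$ is of CFT type and $\phi$ kills all positive weights, then $M_\phi=M/C_1(M)$. We write $c_1(M)$ for its dimension.

We use the following known results.

\begin{enumerate}[label=(W\arabic*)]
\item (Arakawa--Frenkel~\cite{AF}.) The zero modes of $e^{A\alpha_i}$ and $e^{B\alpha_i}$ kill $W_t$. For $\lambda,\mu\in P_+$, the vector $e^{-A\lambda-B\mu}$ generates a simple $W_t$-module $T_{\lambda,\mu}$, with
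\[
\ch T_{\lambda,\mu}=\eta^{-2}\sum_{w\in\sW}\det(w)\,q^{|Aw(\lambda+\varrho)+B(\mu+\varrho)|^2/2}.
\]
It is the intersection of two kernels of screening operators. The $i$th kernel is the module generated by the same vector over $\mathrm{Vir}_i\otimes\pi^\perp_i$, the Virasoro algebra along $\alpha_i$ times the orthogonal Heisenberg algebra. The module $T_{\lambda,0}$ is the Drinfeld--Sokolov reduction of the Weyl module $\mathbb V_\lambda$ at parameter $t$. Under $W_t\cong W_{t'}$, $T_{0,\mu}$ is the reduction of $\mathbb V_\mu$ at parameter $t'$.

\item (Arakawa~\cite{Ar07}, with Kac--Kazhdan linkage.) For $x,x'\in Q\otimes\Q$ put $\pi(x,x')=\pi_{A(\varrho-x)+B(\varrho-x')}$, and let $L(x,x')$ be the simple $W_t$-module with the same highest weight. Then $L(x,x')\cong L(y,y')$ exactly when $y=wx$ and $\sigma y'=w\sigma x'$ for some $w\in\sW$. Every composition factor of $\pi(x,x')$ has the form $L(wx,x')$. (A Fock module has the same composition factors as its Verma module, since both are specialisations of one generically simple family.)

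\item (Arakawa~\cite[\S4]{Ar15}.) The characters $\phi$ of $R_{W_t}$ are the points $\xi$ of the Kostant slice. Evaluating the BRST complex at $\xi$, with the ghosts set to zero, induces an isomorphism $(T_{\lambda,0})_\phi\cong E_\lambda$.
\end{enumerate}
In (W3), $L_{-1}$ acts on $E_\lambda$ as $t\xi$, by the Sugawara formula. Through the Miura map, $\phi$ is the restriction of a point $\zeta\in\h_\C=\operatorname{Spec}R_{\pi_0}$. The eigenvalues of $t\xi$ are then the $(A\mu,\zeta)$, with $\mu$ a weight of $E_\lambda$. For $T_{0,\lambda}$ they are the $(B\mu,\zeta)$.

\begin{lemma}\label{lem:fock}
\begin{enumerate}
\item Let $x,x'$ be strictly dominant. Then $L(x,x')$ occurs in $\pi(y,y')$ only if $y=wx$ and $\sigma y'=w\sigma x'$ for some $w\in\sW$, and then it occurs once.
\item For $P\in AQ+BQ$, the space $\Hom(T_{\lambda,0},\pi_P)$ is $\C$ if $P=-A\lambda$ and $0$ otherwise. The same holds for $T_{0,\lambda}$ and $-B\lambda$.
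\item The free-field intertwining operator maps $T_{\lambda,0}\times T_{0,\mu}$ into $T_{\lambda,\mu}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By (W2), $y\in\sW x$ and $y'\in\sW x'$. The lowest weight of $\pi(y,y')$ exceeds that of $L(x,x')$ by $(x,\sigma x')-(y,\sigma y')$. This is positive unless $y$ and $\sigma y'$ lie in the same chamber.

(2) By (1), a nonzero map sends the top vector to a multiple of $e^P$, and $\pi_P=\pi(w(\lambda+\varrho),\sigma^{-1}w\sigma\varrho)$. For every $\zeta$, the vector $e^P$ spans $(\pi_P)_\zeta$, on which $L_{-1}$ acts by $(P,\zeta)$. So $P\in AQ$ by (W3), which forces $w=1$.

(3) By the description of the kernels in (W1), this follows from the Virasoro fusion rule $L_{n,1}\boxtimes L_{1,n'}\cong L_{n,n'}$~\cite{CJORY}.
\end{proof}

\subsection{Intertwining operators}
Let $F(u_1,\dots,u_n)$ be a product of intertwining operators, with $u_i$ inserted at $z_i$ and values in $M$, followed by a functional $\psi$ on $M_\phi$. For $p\ge1$ the Jacobi identity gives
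\begin{equation}\label{eq:ward}
F(\dots,b_{(-p)}u_i,\dots)=\delta_{p,1}\phi(b)F+\sum_{k\ne i}\sum_{l\ge0}\binom{-l-1}{p-1}\frac{F(\dots,b_{(l)}u_k,\dots)}{(z_i-z_k)^{p+l}} .
\end{equation}
Suppose that $M_\phi=M/C_1(M)$. By induction on weight, every value of $F$ is a combination, with rational coefficients, of its values on lifts of bases of the $C_1$-quotients. For $n=2$ those values satisfy a first-order linear system. They determine $\psi$ if the operator $M_1\times M_2\to M$ is surjective. This is Nahm's inequality~\cite{Nahm}:
\begin{equation}\label{eq:nahm}
c_1(M)\le c_1(M_1)\,c_1(M_2).
\end{equation}

Let $\Y$ be an intertwining operator $\mathbb V_\lambda\times\mathbb V_\mu\to\mathbb V_\nu$. Tensored with the ghost vertex operator, it is compatible with the BRST differential. So it induces an operator $H\Y\colon T_{\lambda,0}\times T_{\mu,0}\to T_{\nu,0}$. Identities between products and iterates of the $\Y$ pass to the $H\Y$.

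\begin{lemma}\label{lem:red}
Let $\psi\in E_\nu^*$, regarded as a functional on $\mathbb V_\nu$ and on $T_{\nu,0}$ by evaluation at $\xi$. Define $\Psi(z)\in(E_\lambda\otimes E_\mu)^*$ by $\Psi(z)(x\otimes y)=\psi(\Y(x,z)y)$. Then
\begin{equation}\label{eq:kz}
\partial_z\Psi=\Psi\circ t\,(\xi\otimes1+\Omega/z).
\end{equation}
On lifts of bases of $E_\lambda$ and $E_\mu$ we have $\psi\circ H\Y=\Psi\circ g(z)$, where the matrix $g\in1+z^{-1}\End(E_\lambda\otimes E_\mu)[z^{-1}]$ does not depend on $\nu$, $\Y$ or $\psi$. The map $\Y\mapsto H\Y$ is injective.
\end{lemma}

\begin{proof}
Equation~\eqref{eq:kz} follows from the Sugawara formula and~\eqref{eq:ward}. Next apply~\eqref{eq:ward} in the BRST complex to cocycles representing the lifts, until all creation modes are removed. The terms without a power of $z^{-1}$ give evaluation at $\xi$, so $g(\infty)=1$. If $H\Y=0$, then $\Psi=0$ for every $\psi$. The leading coefficients of these series form the map $E_\lambda\otimes E_\mu\to E_\nu$ that determines $\Y$.
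\end{proof}

\section{An embedding in a lattice algebra}\label{sec:emb}

\subsection{The lattice}
Indices are read modulo $r$. The maps $t\mapsto a_j-1/(3t)$ are contractions of $[1,\infty)$, so there are unique $t_j>1$ with
\[
t_j+\frac1{3t_{j+1}}=a_j .
\]
The product of matrices in~\eqref{eq:a} has eigenvector $(\sqrt3\,t_1,1)$, so $\varepsilon=\prod_j\sqrt3\,t_j$. If one $t_j$ were rational then all would be, and so would the unit $\varepsilon^2>1$. Hence every $t_j$ is irrational.

Take copies $\h_k$ of $\h$, called \emph{nodes}, with data $A_k,B_k,\omega_k$ and $W_k=W_{t_k}$. Put $\bW=\bigotimes_kW_k$. The \emph{edge} $j$ joins the nodes $j$ and $j+1$. Define
\[
\beta_j\nu=A_j\nu+B_{j+1}\nu\in\h_j\oplus\h_{j+1},\qquad \beta\boldsymbol\nu=\sum_j\beta_j\nu_j,\qquad\Lambda=\beta(Q^r).
\]
Then $|\beta\boldsymbol\nu|^2=\sum_ja_j|\nu_j|^2-2\sum_j(\nu_j,\sigma\nu_{j-1})$ is even. For rational $\boldsymbol\nu$, the component $\gamma_k$ of $\gamma=\beta\boldsymbol\nu$ is nonzero exactly when $k$ is an end of an edge with $\nu_j\ne0$. In particular, \emph{a nonzero $\gamma\in\Lambda\otimes\Q$ is nonzero at two or more nodes}.

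For $\mathbf w\in\sW^r$ let $\Lambda_{\mathbf w}$ be the image of $Q^r$ under $\boldsymbol\nu\mapsto(A_kw_k\nu_k+B_k\nu_{k-1})_k$. This map is block cyclic and $A_k^{-1}B_k=-s/(\sqrt3\,t_k)$, so
\begin{equation}\label{eq:covol}
\operatorname{covol}\Lambda_{\mathbf w}=\varepsilon\det(1-\varepsilon^{-1}g_{\mathbf w}),\qquad g_{\mathbf w}=w_r^{-1}s\cdots w_1^{-1}s\in\sW s .
\end{equation}
Thus $\Lambda$ is positive definite of rank $2r$, with covolume $\varepsilon-\varepsilon^{-1}=\sqrt N$. Put $G=\Lambda^*/\Lambda$.

Let $U$ be the lattice vertex algebra of $\Lambda$, graded by $\sum_k\omega_k$. Its simple modules are $U^g=\bigoplus_{\gamma\in g}U_\gamma$ for $g\in G$, where $U_\gamma=\bigotimes_k\pi_{\gamma_k}$ is the space of \emph{charge} $\gamma$. Only finitely many charges occur below any given weight. Let $\Lambda_+$ be the set of nonempty sums of the $\beta_j\alpha_i$. Order $\Lambda^*$ by an injective homomorphism to $\mathbb R$ that is positive on $\Lambda_+$.

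\subsection{Deforming the free-field embedding}
Let $\fa_k$ be the span of the modes $L_n$, $n\ge-1$, of $\omega_k$, and put $\fa_J=\bigoplus_{k\in J}\fa_k$. Cochains of these Lie algebras are required to vanish when any index $n$ is large. Write $\partial_k$ for the mode $L_{-1}$ of $\omega_k$, and $\partial=\sum_k\partial_k$.

\begin{lemma}\label{lem:van}
$H^p(\fa_J,U_\gamma)=0$ in each of the following cases:
\begin{enumerate}
\item $\gamma_k\ne0$ for more than $p$ nodes $k\in J$;
\item for some $k\in J$, $\gamma_k$ is $A_k\nu$ or $B_k\nu$ with $\nu\in Q$ and $\hgt\nu\ge2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The cochain complex is a tensor product over the nodes. For $P\ne0$, $L_{-1}$ is injective on $\pi_P$, so that factor has no $H^0$. This proves (1). The cohomology of a factor is computed by its cochains of $L_0$-weight zero, and their values have integer weight at most $1$. In case (2) there are no such vectors, because by~\eqref{eq:h} the lowest weight is irrational or equal to $\hgt\nu$.
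\end{proof}

Put $X_{j,i}=e^{\beta_j\alpha_i}$. It has weight $1$ at each of the nodes $j$ and $j+1$.

\begin{proposition}\label{prop:vir}
$U$ contains commuting Virasoro vectors of weight $2$,
\[
\omega_k'=\omega_k+\sum_i(X_{k,i}-X_{k-1,i})+(\text{terms with other charges in }\Lambda_+),
\]
with the same central charges as the $\omega_k$. Moreover $\sum_k\omega_k'-\sum_k\omega_k\in\partial^2U$, so the two sums have the same $L_0$ and $L_{-1}$.
\end{proposition}

\begin{proof}
Write $[u_\ell v]=\sum_{n\ge0}\ell^nu_{(n)}v/n!$. We solve the relations one charge at a time, in increasing order. Suppose they hold in all charges below $\gamma\in\Lambda_+$. By the Jacobi identity, their defect in charge $\gamma$ is a $2$-cocycle of the Lie conformal algebra $\mathrm{Vir}^{\oplus r}$ with values in $U_\gamma$. If it is a coboundary, we remove it by adding weight-$2$ vectors of $U_\gamma$ to the $\omega'_k$. Only finitely many charges can occur.

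\emph{Step 1: most charges.} By Bakalov--Kac--Voronov~\cite{BKV}, the conformal cohomology group in question is the middle term of an exact sequence
\[
H^2(\fa_J,U_\gamma)\to H^2(\mathrm{Vir}^{\oplus r},U_\gamma)\to H^3(\fa_J,U_\gamma),
\]
where $J$ is the set of all nodes. By Lemma~\ref{lem:van}(1) it vanishes unless $\gamma$ is supported on at most three nodes. As $r\ge5$, this means one edge or two adjacent edges. Lemma~\ref{lem:van}(2), applied at the end nodes, leaves only $\gamma=\beta_j\alpha_i$ and $\gamma=\beta_j\alpha_i+\beta_{j+1}\alpha_{i'}$. We treat these directly, taking $j=1$. With $h_k=h(\gamma_k)$,
\[
[{\omega_k}_\ell e^\gamma]=(\partial_k+h_k\ell)e^\gamma,\qquad[{e^\gamma}_\ell\,\omega_k]=(h_k(\ell+\partial)-\partial_k)e^\gamma .
\]

\emph{Step 2: one edge.} Let $X=X_{1,i}$. In its charge, $[{\omega_1'}_\ell\omega_1']$ is $(\partial_1+\ell)X+(\ell+\partial_2)X=(\partial+2\ell)X$, as required. The case of $\omega_2'$ is the same. The mixed bracket is $-(\partial_1+\ell)X+(\ell+\partial_1)X=0$.

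\emph{Step 3: two edges.} Let $X=X_{1,i}$ and $X'=X_{2,i'}$. Their charges have inner product $-(\alpha_{i'},\sigma\alpha_i)$. If $i=i'$ they commute, and there is no defect.

If $i\ne i'$ the inner product is $-2$, and $Z=X_{(1)}X'=\pm e^\gamma$ has weights $1,0,1$ at the three nodes. The vectors $B_2\alpha_i$ and $A_2\alpha_{i'}$ are collinear, so $B_2\alpha_i=u\gamma_2$ for a scalar $u$. Hence
\[
[X_\ell X']=(\ell+\partial_1+u\partial_2)Z,\qquad[X'_\ell X]=(\ell+(1-u)\partial_2+\partial_3)Z .
\]
Add $uZ$, $-Z$ and $(1-u)Z$ to $\omega_1',\omega_2',\omega_3'$. In charge $\gamma$, the brackets for the pairs $(1,3)$, $(1,2)$, $(3,2)$ become the following operators applied to $Z$:
\begin{align*}
(1-u)(\partial_1+\ell)+u(\ell+\partial_1+\partial_2)-(\ell+\partial_1+u\partial_2)&=0,\\
-(\partial_1+\ell)-u\partial_2+(\ell+\partial_1+u\partial_2)&=0,\\
-(\partial_3+\ell)-(1-u)\partial_2+(\ell+(1-u)\partial_2+\partial_3)&=0 .
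\end{align*}
The pair $(2,2)$ gives $-[X_\ell X']-[X'_\ell X]=-(\partial+2\ell)Z$, as required. The pairs $(1,1)$ and $(3,3)$ are as in Step~2, and the other nodes do not contribute.

\emph{Step 4: the sum.} Suppose $x\in U$ has charges in $\Lambda_+$ and $x_{(0)}$ kills every $\omega_k'$. We claim that $x\in\partial U$. Otherwise take the least $\gamma$ with $x_\gamma\notin\partial U$. Then $(x_\gamma)_{(0)}\omega_k=0$, so $\partial_kx_\gamma\in\partial U$ by skew-symmetry. Choose $k$ with $\gamma_k\ne0$. Since $\gamma$ is nonzero at another node too, $U_\gamma$ is free over $\C[\partial_k,\partial]$. So $x_\gamma\in\partial U$, a contradiction.

The claim applies to $x=\sum_k(\omega_k'-\omega_k)$ and gives $x=\partial y$. Now $y_{(0)}=-x_{(1)}$ also kills the $\omega_k'$, which have weight $2$ for both sums. So $y\in\partial U$.
\end{proof}

\begin{theorem}\label{thm:emb}
There is a homomorphism $\iota\colon\bW\to U$ with $\iota(\omega_k)=\omega_k'$, such that $\iota(b)-b$ has charges in $\Lambda_+$ for every $b$.
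\end{theorem}

\begin{proof}
Fix $j$, and let $J$ be the set of the other nodes. We extend a homogeneous $b\in W_j$, charge by charge, to a vector of the same weight that commutes with the $\omega_k'$, $k\in J$. The obstruction in charge $\gamma$ lies in $H^1(\fa_J,U_\gamma)$. By Lemma~\ref{lem:van} this group vanishes unless $\gamma$ is $\beta_j\alpha_i$ or $\beta_{j-1}\alpha_i$.

For $\gamma=\beta_j\alpha_i$ write $X_{j,i}=S\otimes S'$. We need a vector $b_\gamma$ on the nodes $j,j+1$ with
\[
[{\omega_{j+1}}_\ell\,b_\gamma]=[{X_{j,i}}_\ell\,b]=\operatorname{Res}_zS(z)b\otimes e^{z(\ell+\partial)}S'.
\]
By (W1) the series $S(z)b$ has no residue, so it equals $\partial_zf(z)$ for a Laurent series $f$. Also $[{\omega_{j+1}}_\ell\,e^{z\partial}S']=\partial_ze^{z(\ell+\partial)}S'$. So $b_\gamma=-\operatorname{Res}_zf(z)\otimes e^{z\partial}S'$ works. The other case is symmetric.

The extension $\iota(b)$ is unique, since $H^0(\fa_J,U_\gamma)=0$ for $\gamma\in\Lambda_+$. Hence $\iota$ is a homomorphism on $W_j$, and $\iota(\omega_j)=\omega_j'$.

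It remains to see that the images commute. Let $u\in\iota(W_j)$ and $v\in\iota(W_k)$ be homogeneous, with $k\ne j$. Suppose $n\ge0$ is maximal with $y=u_{(n)}v\ne0$. Then $y=\pm v_{(n)}u$. The first expression shows that $y$ has weight $\operatorname{wt}v$ for $\sum_{l\ne j}\omega_l'$. The second shows that it has weight $\operatorname{wt}u$ for $\omega_j'$. But its total weight is $\operatorname{wt}u+\operatorname{wt}v-n-1$, a contradiction.
\end{proof}

From now on $\bW$ acts through $\iota$, and $U$ has conformal vector $\sum_k\omega'_k$. Each $U^g$ is filtered by charge, and the subquotients are the Fock modules $U_\gamma$ with their usual $\bW$-action. The filtration is finite on each weight space.

\section{The algebra $V$}\label{sec:alg}

For $\bl\in P_+^r$ put $\bT_\bl=\bigotimes_kT_{\lambda_k,\lambda_{k-1}}\subset U_{-\beta\bl}$. These simple $\bW$-modules are pairwise non-isomorphic. Write $\bT_{j,\lambda}$ when $\lambda_j=\lambda$ and the other entries vanish.

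Put $\qdim M=\lim_{q\to1^-}\ch M/\ch\bW$ when the limit exists. By (W1) and Weyl's dimension formula, $T_{\lambda,\mu}$ contributes a factor $\dim E_\lambda\dim E_\mu$. So $\qdim\bT_\bl=\prod_j(\dim E_{\lambda_j})^2$. By (W3), $c_1(\bT_{j,\lambda})=(\dim E_\lambda)^2$.

\begin{lemma}\label{lem:growth}
Let $M\to M_0$ be a surjection of graded $\bW$-modules whose kernel $K$ embeds in $U$. If $c_1(M)\le\qdim M_0<\infty$, then $K=0$.
\end{lemma}

\begin{proof}
The module $M$ is spanned by ordered monomials in the modes $b_{(-p)}$, $p\ge1$, of the free generators, applied to a complement of $C_1(M)$. So $\limsup\ch M/\ch\bW\le c_1(M)$, and hence $\qdim K=0$.

If $K\ne0$, its associated graded contains a homogeneous vector $u\ne0$ of some $U_\gamma$. The map $b\mapsto b_{(-1)}u$ is injective on the Heisenberg algebra, because its part of top polynomial degree is multiplication of polynomials. So $\liminf\ch K/\ch\bW\ge1$, a contradiction.
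\end{proof}

\begin{proposition}\label{prop:V}
Each $\bT_\bl$ lifts to a $\bW$-submodule of $U$, whose other terms have charges in $-\beta\bl+\Lambda_+$. The sum
\[
V=\bigoplus_{\bl\in P_+^r}\bT_\bl
\]
is a vertex operator subalgebra of CFT type with $V_1=0$. Each $I_j=\bigoplus_\lambda\bT_{j,\lambda}$ is a subalgebra. Its vertex operator is a combination of operators $H\Y\otimes H\Y'$ on the nodes $j,j+1$, tensored with the vertex operators of the other $W_k$.
\end{proposition}

\begin{proof}
\emph{Step 1: an extension lemma.} Consider an extension of $T\otimes T'$ by $\pi\otimes\pi'$ over a tensor product of two algebras. Assume that $T,T'$ are simple and $\Hom(T,\pi)=\Hom(T',\pi')=0$. Apply $\Hom(T,-)$ on each generalised eigenspace of the second $L_0$. The connecting map $T'\to\Ext^1(T,\pi)\otimes\pi'$ is linear over the second algebra, so it vanishes. Hence $\Hom(T,-)$ of the extension is $T'$, and the extension splits.

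\emph{Step 2: one edge.} If $\gamma\ne-\beta_j\lambda$, the two charges differ at two nodes. By Lemma~\ref{lem:fock}(2) and Step~1, both $\Hom$ and $\Ext^1$ from $\bT_{j,\lambda}$ to $U_\gamma$ vanish. So $\bT_{j,\lambda}$ lifts, charge by charge, and $U$ contains exactly one copy of it. Lemma~\ref{lem:fock}(2) also shows that the module with $T_{\nu,0}$ at node $j$, $T_{0,\nu'}$ at node $j+1$ and vacua elsewhere does not embed in $U$ if $\nu\ne\nu'$.

\emph{Step 3: products on one edge.} Let $\Y_0\colon\bT_{j,\lambda}\times\bT_{j,\mu}\to M_0$ be the direct sum of the $H\Y\otimes H\Y'$, where $\Y$ and $\Y'$ run over bases of intertwining operators with all possible targets. It is surjective by Lemma~\ref{lem:red}, and $\qdim M_0=(\dim E_\lambda\dim E_\mu)^2$.

Let $M\subset U\oplus M_0$ be the image of $(Y,\Y_0)$, where $Y$ is the vertex operator of $U$. By~\eqref{eq:nahm} and Lemma~\ref{lem:growth}, the projection $M\to M_0$ is an isomorphism. So $Y$ factors through $\Y_0$. With Step~2, this proves the statements on $I_j$.

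\emph{Step 4: different edges.} For $\bW$-submodules of $U$, write $M_1\cdot M_2$ for the span of all $u_{(n)}v$. This product is commutative and associative. We claim that $\bT_{1,\lambda_1}\cdots\bT_{r,\lambda_r}$ is a lift of $\bT_\bl$. Its projection to the lowest charge is $\bT_\bl$, by Lemma~\ref{lem:fock}(3). Its $c_1$ is at most $\qdim\bT_\bl$, by~\eqref{eq:nahm}. So the projection is injective by Lemma~\ref{lem:growth}. Hence $V=I_1\cdots I_r$, which is a subalgebra.

\emph{Step 5: weights.} The lowest weight of $\bT_\bl$ is
\[
\sum_j\Big(\tfrac{a_j}2(\lambda_j,\lambda_j+2\varrho)-(\lambda_j,\sigma\lambda_{j-1})-2(\lambda_j,\sigma\varrho)\Big).
\]
Since $a_j\ge2$, it is at least
\begin{equation}\label{eq:wt}
\sum_j\Big(\big(1-\tfrac1{\sqrt3}\big)|\lambda_j|^2+2(\lambda_j,\varrho-\sigma\varrho)\Big).
\end{equation}
As $(\varpi_i,\varrho-\sigma\varrho)=2,4$, this exceeds $4$ for $\bl\ne0$.
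\end{proof}

The undeformed embedding would give an algebra with the same character that is not simple. The next lemma is where the terms $X_{j,i}$ matter.

\begin{lemma}\label{lem:first}
The product $\bT_{j,\lambda}\cdot\bT_{j,\mu}$ contains $\bT_{j,\lambda+\mu}$. If $\alpha=\alpha_i$ satisfies $(\alpha,\lambda)>0$ and $(\alpha,\mu)>0$, it also contains $\bT_{j,\lambda+\mu-\alpha}$.
\end{lemma}

\begin{proof}
The first statement is seen in the lowest charge.

Let $v_\lambda=e^{-\beta_j\lambda}+\cdots$ be the top vector of $\bT_{j,\lambda}$, and let $p_\lambda$ be its component of charge $\beta_j(\alpha-\lambda)$. Write $X_{j,i}=S\otimes S'$, $\theta_\lambda=t_j(\alpha,\lambda)$ and $\theta'_\lambda=t'_{j+1}(\alpha,\lambda)$. In the series $S(x)e^{-A_j\lambda}$, the coefficient of $x^{n-\theta_\lambda}$ has weight $h(-A_j\lambda)+n+1-\theta_\lambda$. Since $v_\lambda$ is an eigenvector of $(\omega_j')_{(1)}$, it follows that, up to the lattice cocycle,
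\[
p_\lambda=-\operatorname{Res}_x\Big(\int^xS(x)e^{-A_j\lambda}\Big)\otimes S'(x)e^{-B_{j+1}\lambda}.
\]
The primitive is taken term by term, which is possible because $\theta_\lambda$ is irrational.

Put $f=x^{-\theta_\mu}(x-1)^{-\theta_\lambda}$ and $\tilde f=x^{-\theta'_\mu}(x-1)^{-\theta'_\lambda}$. Up to sign, the rational function $f\tilde f$ is the lattice correlation function of $X_{j,i}$, $e^{-\beta_j\lambda}$, $e^{-\beta_j\mu}$ at $x,1,0$. The coefficient of $e^{\beta_j(\alpha-\lambda-\mu)}$ in $Y(v_\lambda,1)v_\mu$ receives one term from $p_\mu$ and one from $p_\lambda$. It equals
\[
\pm\sum_{p\in\{0,1,\infty\}}\operatorname{Res}_{x=p}\Big(\int^xf\Big)\tilde f\,dx ,
\]
with the termwise primitive at each point. The term at $\infty$ may be included because $f\tilde f=O(x^{-4})$.

This sum is the Poincar\'e pairing of $f\,dx$ and $\tilde f\,dx$ in the twisted first cohomology groups of $\mathbb P^1\setminus\{0,1,\infty\}$~\cite{CM}. These groups are one-dimensional and dual to each other. Both classes are nonzero, since their periods are beta values at irrational arguments with irrational sum. So the coefficient is nonzero.

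Among the possible summands of the product, only $\bT_{j,\lambda+\mu}$ and $\bT_{j,\lambda+\mu-\alpha}$ can involve this charge. The lowest weight of the first exceeds the weight of $e^{\beta_j(\alpha-\lambda-\mu)}$ by $a_j(\alpha,\lambda+\mu)-2>0$. So the second occurs.
\end{proof}

\begin{theorem}\label{thm:simple}
For every $\lambda$, the product $\bT_{j,\lambda}\cdot\bT_{j,\lambda}$ contains $\bW$. The algebra $V$ is simple and self-contragredient.
\end{theorem}

\begin{proof}
\emph{Step 1: quantum groups.} At irrational level, the Weyl modules form a tensor category equivalent to the finite-dimensional modules of the quantum group~\cite{KL,NT1}. Let $E_\lambda$ and $E'_\lambda$ now denote the simple modules of the quantum groups for the parameters $t_j$ and $t'_{j+1}$. By Proposition~\ref{prop:V}, the vertex operator of $I_j$ defines a product on $\bigoplus_\lambda E_\lambda\otimes E'_\lambda$ that is equivariant for both.

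This product is associative. Indeed, iterates of the $H\Y$ are expressed in products by the same coefficients as iterates of the $\Y$. Products of the basis operators $H\Y\otimes H\Y'$ are linearly independent, because $\Y_0$ is surjective. So we may compare coefficients in the associativity of $Y$.

\emph{Step 2: no channel vanishes.} Let $K_{\mu\lambda}\subset E_\mu\otimes E_\lambda$ be the submodule of those $y$ for which the product kills $y\otimes E'_\mu\otimes E_\lambda'$. Suppose it contains a highest weight vector
\[
y=u_\mu\otimes x+\sum_if_iu_\mu\otimes x_i+\cdots,
\]
where $u_\mu$ is the highest weight vector of $E_\mu$ and necessarily $x\ne0$. If $e_ix\ne0$, the equation $e_iy=0$ shows that $(\alpha_i,\mu)>0$ and that $x_i$ is a nonzero multiple of $e_ix$.

Put $\mu'=\mu+\varpi_i-\alpha_i$. The module $E_{\mu'}$ occurs once in $E_{\varpi_i}\otimes E_\mu$; let $p$ be the projection onto it. The product is nonzero in this channel by Lemma~\ref{lem:first}. So associativity gives
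\[
(p\otimes1)(u_{\varpi_i}\otimes y)\in K_{\mu'\lambda}.
\]
We have $p(u_{\varpi_i}\otimes u_\mu)=0$ and $p(u_{\varpi_i}\otimes f_iu_\mu)\ne0$. So this is a highest weight vector whose leading term is a nonzero multiple of $u_{\mu'}\otimes e_ix$.

Repeating, we reach $u_{\mu''}\otimes u_\lambda\in K_{\mu''\lambda}$ for some $\mu''$. This contradicts the first part of Lemma~\ref{lem:first}. So every $K_{\mu\lambda}$ vanishes. The invariant vector of $E_\lambda\otimes E_\lambda$ then gives the first assertion, and $I_j$ is simple.

\emph{Step 3.} Every $I_j$ embeds in the simple quotient of $V$. In a simple vertex operator algebra, a product of nonzero subspaces is nonzero. So each $\bT_\bl=\bT_{1,\lambda_1}\cdots\bT_{r,\lambda_r}$ survives, and $V$ is simple. It is self-contragredient since $V_1=0$~\cite{Li94}.
\end{proof}

\section{Characters}\label{sec:chars}

We have $\ch U_\gamma=\eta^{-2r}q^{|\gamma-\gamma_*|^2/2}$, where $\gamma_*=\beta(\varrho,\dots,\varrho)\in\Lambda$. So the lowest weight $h_*<0$ in $\bigoplus_gU^g$ is attained only by $e^{\gamma_*}\in U$, and it corresponds to the power $q^{-r/12}$. Poisson summation gives
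\begin{equation}\label{eq:SU}
\ch U(-1/\tau)=N^{-1/2}\sum_g\ch U^g(\tau).
\end{equation}

\begin{proposition}\label{prop:char}
The coefficient of $q^{-r/12}$ in $\ch V(-1/\tau)$ is $N^{-1/2}(1+\varepsilon^6)^{-1}$.
\end{proposition}

\begin{proof}
With $x_j=\lambda_j+\varrho$, (W1) gives
\[
\eta^{2r}\ch\bT_\bl=q^{\sum_ja_j|x_j|^2/2}\prod_j\sum_{w\in\sW}\det(w)\,q^{-(wx_j,\sigma x_{j-1})}.
\]
Each $x_j$ occurs in two alternating factors. So this expression is $\sW$-invariant in each $x_j$ and vanishes on the walls. Summing over all of $Q^r$, we obtain
\[
\ch V=12^{-r}\eta^{-2r}\sum_{\mathbf w\in\sW^r}\det(w_1\cdots w_r)\,\theta_{\Lambda_{\mathbf w}}.
\]
By Poisson summation, the required coefficient is the average of $\det(w_1\cdots w_r)/\operatorname{covol}\Lambda_{\mathbf w}$.

In~\eqref{eq:covol}, $g_{\mathbf w}$ is uniformly distributed over $\sW s$. This coset consists of six reflections, which have sign $+$, and the six rotations through odd multiples of $\pi/6$, which have sign $-$. The rotations give the covolumes $\sqrt3(a-1)$, $\sqrt3\,a$ and $\sqrt3(a+1)$, each twice. So the average is
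\[
\frac1{2\sqrt N}-\frac{3a^2-1}{6\sqrt3\,a(a^2-1)}=\frac1{2\sqrt N}\Big(1-\frac{\varepsilon^3-\varepsilon^{-3}}{\varepsilon^3+\varepsilon^{-3}}\Big).
\]
Here we used
\begin{equation}\label{eq:cube}
\varepsilon^3-\varepsilon^{-3}=\sqrt N\,(N+3),\qquad\varepsilon^3+\varepsilon^{-3}=3\sqrt3\,a(a^2-1).
\end{equation}
This is the stated value.
\end{proof}

\section{$C_2$-cofiniteness}\label{sec:c2}

\begin{lemma}\label{lem:fin}
$R_V$ is a finitely generated $R_\bW$-module.
\end{lemma}

\begin{proof}
Let $\psi$ be a functional on $V_d$ that kills $C_2(V)$ and the subspace $C_1(V)$ formed with $\bW$. By the graded Nakayama lemma, it suffices to show that $\psi=0$ for large $d$.

If $\bT_\bl$ meets $V_d$, then by Lemma~\ref{lem:first} and~\eqref{eq:wt} it lies in a product of $n=O(\sqrt d)$ modules $\bT_{j,\varpi_i}$. By~\eqref{eq:ward}, it is enough to test $\psi$ on the coefficients of $Y(u_1,z_1)\cdots Y(u_n,z_n)\mathbf 1$, with the $u_i$ in a fixed finite set of homogeneous vectors. A coefficient of weight $d$ lies in the term $F^{d-\sum\operatorname{wt}u_i}$ of Li's filtration, since $b_{(l)}F^p\subset F^{p-l-1}$~\cite{Li05}. For large $d$, this term is contained in $F^1=C_2(V)$.
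\end{proof}

Suppose a differential module over $\C(z)$ has connection matrix $C+O(1/z)$ at $\infty$. Call the eigenvalues of $C$ its \emph{rates}. They are the coefficients of $z$ in its exponential factors at $\infty$. So the rates of a subquotient form a subset of the original rates, and duality changes their signs.

Let $E=E_{\varpi_1}$ be the seven-dimensional $\mathfrak g$-module. Its set of weights is stable under negation, so we may ignore these signs. Consider~\eqref{eq:kz} on $E\otimes E$. As $t$ is irrational, it has a unique solution
\[
\Psi^\xi=z^{-12t}(\Psi_0+\Psi_1z+\cdots)
\]
with $\Psi_0$ the invariant form. This is the solution given by the vacuum channel.

\begin{lemma}\label{lem:rates}
Every eigenvalue of $t\xi$ on $E$ is a rate of the $\C(z)$-span of the components of $\Psi^\xi$.
\end{lemma}

\begin{proof}
Choose a cocharacter that fixes the semisimple part $\xi_s$ of $\xi$ and contracts its nilpotent part. Each $\Psi_n$ is an equivariant polynomial in $\xi$, so $\Psi^{\xi_s}$ is the weight-zero component of $\Psi^\xi$. We may therefore assume that $\xi$ is semisimple.

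Let $\mathcal S$ be the subbundle of the trivial bundle $(E\otimes E)^*$ on $\mathbb P^1$ cut out by the rational linear relations among the components of $\Psi^\xi$. It is stable under the connection and dual to the span in question.

We compute its degree from the residues of the connection on $\det\mathcal S$. The residue at $0$ is a sum of eigenvalues of $\pm t\Omega$, so it lies in $t\Q$. At $\infty$, a formal gauge transformation $1+O(1/z)$ replaces $\Omega$ by the Casimir tensor of the centraliser of $\xi$. That tensor commutes with $\xi\otimes1$ and is diagonalisable with rational eigenvalues; there is no resonance because $t$ is irrational. So the connection and its exterior powers are formally diagonal, with residues in $t\Q$. A local generator of $\det\mathcal S$ has a coordinate that is a unit, and this identifies $\det\mathcal S$ with one of the diagonal summands. Hence
\[
\deg\mathcal S\in t\Q\cap\Z=\{0\}.
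\]

A subbundle of degree zero in a trivial bundle is constant. Its fibre contains $\Psi_0$ and is stable under $\xi\otimes1$. Since $\Psi_0$ is nondegenerate, every eigenvalue of $\xi$ occurs in the fibre.
\end{proof}

\begin{theorem}\label{thm:c2}
$V$ is $C_2$-cofinite.
\end{theorem}

\begin{proof}
Let $\phi$ be a character of $R_V$, and let $\zeta_k\in\h_\C$ represent its restriction to $R_{W_k}$. By Lemma~\ref{lem:fin} and the Nullstellensatz, it suffices to show that all $\zeta_k$ vanish.

For $u,v\in\bT_{j,\varpi_1}$, the series $\phi(Y(u,z)v)$ lies in $\C[z^{-1}]$, because $\phi$ kills $C_2(V)$. On each $\bT_{j,\nu}$, $\phi$ factors through $(T_{\nu,0})_\phi\otimes(T_{0,\nu})_\phi$. Proposition~\ref{prop:V} and Lemma~\ref{lem:red} therefore give
\[
\sum_{b=1}^{49}\Psi_b(z)\otimes\Psi_b'(z)=R(z),\qquad R\text{ rational}.
\]
Here $b$ runs over bases of the duals of the four summands of $E\otimes E$. The $\Psi_b'$ are the corresponding solutions of~\eqref{eq:kz} at node $j+1$, with parameter $t'_{j+1}$. They form a fundamental system, since their leading coefficients are independent. The $\Psi_b$ are solutions at node $j$.

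By Theorem~\ref{thm:simple}, the $\Psi_b$ of the vacuum channel is a nonzero multiple of $\Psi^\xi$. It is obtained by pairing $R$ with a solution of the system dual to that at node $j+1$. Lemma~\ref{lem:rates} now gives
\[
\{(A_j\mu,\zeta_j)\}\subseteq\{(B_{j+1}\mu,\zeta_{j+1})\},
\]
where $\mu$ runs over the weights of $E$, namely $0$ and the short roots.

Put $n_k=\max_\mu|(A_k\mu,\zeta_k)|$. For a short root $\mu$, the vector $3\sigma\mu$ is a long root, hence a sum of two short roots. Therefore
\[
n_j\le\frac2{3t_{j+1}}\,n_{j+1}\le\frac23\,n_{j+1}.
\]
Going around the cycle gives $n_k=0$, and so $\zeta_k=0$, for all $k$.
\end{proof}

\section{Rationality and the near-group}\label{sec:rat}

From now on $a$ is odd, and hence so is $N$. Let $\cD=\mathrm{Rep}\,V$ be the category of grading-restricted generalised $V$-modules. We use three general theorems.

\begin{enumerate}[label=(T\arabic*)]
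\item (McRae~\cite{Mc21,Mc26}.) For an $\mathbb N$-graded, simple, self-contragredient, $C_2$-cofinite vertex operator algebra, $\cD$ is a finite ribbon category with nondegenerate braiding. It need not be semisimple.

\item (Coulembier--Stroi\'nski--Zorman~\cite{CSZ}; Shimizu--Yadav~\cite{SY}.) A simple commutative algebra $U$ in such a category is exact. Its modules form a finite tensor category $\cD_U$, with
\[
\mathcal Z(\cD_U)\simeq\cD\boxtimes(\cD_U^{\rm loc})^{\rm rev},\qquad\FP\cD_U=\FP U\cdot\FP\cD_U^{\rm loc}.
\]
The forgetful functor from the centre sends $Y\boxtimes X$ to $Y\otimes X$. If $U$ is symmetric Frobenius, then $\cD_U$ is pivotal.

\item (Shimizu~\cite{Sh1,Sh2}.) Let $\mathcal C$ be a pivotal finite tensor category, and let $I$ be the right adjoint of the forgetful functor $\mathcal Z(\mathcal C)\to\mathcal C$. Then $\mathcal C$ has at most $\dim\End I(\mathbf 1)$ simple objects. It is unimodular if $\Hom(I(\mathbf 1),\mathbf 1)\ne0$. In that case, equality holds exactly when $\mathcal C$ is semisimple.
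\end{enumerate}

Theorems~\ref{thm:simple} and~\ref{thm:c2} allow us to apply (T1). By~\cite{HKL,CKM}, $U$ is a simple commutative algebra in $\cD$ with trivial twist. Its local modules are the modules of the lattice algebra. They form a pointed fusion category with simple objects $U^g$. Put $\cN=\cD_U$.

\subsection{Restriction of the lattice modules}

\begin{proposition}\label{prop:hom}
For $g,g'\in G$,
\[
\dim\Hom_V(U^{g'},U^g)\le\delta_{g',g}+\delta_{g',-g}.
\]
For $g\ne0$, $V$ is not a composition factor of $U^g$.
\end{proposition}

\begin{proof}
For $\gamma=\sum_j\beta_j(\varrho-x_j)\in g$, put $L(\gamma)=\bigotimes_kL(x_k,x_{k-1})$.

\emph{Step 1: multiplicities.} Suppose that all $x_j$ are strictly dominant. By Lemma~\ref{lem:fock}(1), $L(\gamma)$ occurs in $U_{\gamma'}$ only if $\gamma'$ has labels $w_jx_j$ with $w_j=sw_{j-1}s$ for all $j$, and then it occurs once. Since $r$ is odd, $w_1$ commutes with $s$. So the $w_j$ are all $1$ or all $-1$, and $\gamma'$ is $\gamma$ or $2\gamma_*-\gamma$. Thus
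\begin{equation}\label{eq:mult}
[U^{g'}:L(\gamma)]=\delta_{g',g}+\delta_{g',-g}.
\end{equation}

\emph{Step 2: submodules.} Let $S\ne0$ be a $V$-submodule of $U^g$. We claim that $L(\gamma)$ occurs in $S$ once all $(x_j,\alpha_i)$ are large.

The associated graded of $S$ is stable under the lattice fields $e^{-\beta_j\varpi_i}$, which are leading terms of fields of $V$. It contains a nonzero vector $p\,e^{\gamma'}$, with $p$ a polynomial in the creation operators $b(-n)$. Apply such fields, with charges $\delta_l$ at points $z_l$, and take the coefficient of the top vector. Up to a nonzero factor, the result is $p$ evaluated at
\[
b(-n)=-\sum_l(b,\delta_l)z_l^{-n}.
\]
If each of the $2r$ fields is used often enough, the power sums that occur are algebraically independent. So the result is nonzero. Hence $e^\gamma\in\operatorname{gr}S$, which proves the claim.

\emph{Step 3.} Choose $\gamma$ so that Step~2 applies to every simple summand of the socle of $U^g$. By~\eqref{eq:mult}, this socle is simple for $g\ne0$. For $g=0$ it has length at most two, and it contains $V$ exactly once, because $\Hom_V(V,U)=\ker\partial=\C\mathbf 1$. So the socle is always multiplicity-free.

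Embedding $U^g$ in its injective hull, we get
\[
\dim\Hom_V(U^{g'},U^g)\le\sum_{S\subset\operatorname{soc}U^g}[U^{g'}:S]\le[U^{g'}:L(\gamma)].
\]
This is the first statement. The second follows from~\eqref{eq:mult} and Step~2 applied to $V\subset U$.
\end{proof}

\subsection{Semisimplicity}

\begin{theorem}\label{thm:rat}
$V$ is strongly rational, $U=V\oplus M$ with $M$ simple, and $\cN$ is a fusion category with $N+1$ simple objects.
\end{theorem}

\begin{proof}
The dual of $U$ is a simple local $U$-module with $V$ as a quotient in $\cD$. By Proposition~\ref{prop:hom} it is $U$ itself. So $U$ is Frobenius. It is symmetric, being commutative with trivial twist. Hence $\cN$ is pivotal.

By (T2) and adjunction, $I(\mathbf 1)=\bigoplus_gU^g\boxtimes U^{-g}$. This object maps onto $\mathbf 1$, so $\cN$ is unimodular. Since $N$ is odd, Proposition~\ref{prop:hom} gives
\[
\dim\End I(\mathbf 1)=\sum_g\dim\End_V(U^g)\le N+1 .
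\]

Suppose that the $U^g$ were the only simple objects of $\cN$. They are invertible, and
\[
\Ext^1_\cN(U^{g'},U^{g'+g})=\Ext^1_\cN(U,U^g)=\Ext^1_\cD(V,U^g).
\]
For $g=0$ this vanishes, as in any finite tensor category over $\C$~\cite[Theorem~4.4.1]{EGNO}. For $g\ne0$, every $\gamma\in g$ is nonzero at two nodes. So $H^1(\fa_J,U_\gamma)=0$ for the set $J$ of all nodes, by Lemma~\ref{lem:van}. In any extension of $V$ by $U^g$, the vacuum therefore lifts, charge by charge, to a vector killed by $L_{-1}$. Such a vector splits the extension~\cite{Li94}.

It would follow that $\cN=\cD_U^{\rm loc}$. Then $\FP U=1$ and $U=V$, which is false because $h_*<0$.

So $\cN$ has at least $N+1$ simple objects. By (T3) it has exactly $N+1$, it is semisimple, and $\dim\End_V(U)=2$. Then $\mathcal Z(\cN)$ is semisimple, and so is its factor $\cD$. Hence $V$ is rational, and $U$ has two simple summands.
\end{proof}

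\subsection{The multiplicity}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\rho$ be the simple object of $\cN$ that is not local. By uniqueness it is self-dual and fixed by $G$. So $\rho^{\otimes2}=\bigoplus_gg\oplus n\rho$ for some $n$.

Let $F=U\otimes-\colon\cD\to\cN$ be induction. By adjunction and Proposition~\ref{prop:hom}, $F(M)=\mathbf 1\oplus m\rho$ for some $m$. Put $d=\FP\rho$. Then (T2) gives $2N+nd=N(2+md)$, so $n=mN$. It remains to show that $m=N+3$.

As $\cN$ is semisimple, the connected Frobenius algebra $U$ is separable, so $\dim U\ne0$. By Kirillov--Ostrik~\cite{KO}, $\cN$ is spherical and $F$ preserves dimensions. The dimension $d'$ of $\rho$ is nonzero, so all $g$ have dimension $1$ and $d'^2=N+mNd'$. Thus $d'$ is $d$ or $-N/d$.

By Huang~\cite{Huang}, the characters of $V$ transform by the normalised categorical $S$-matrix. So for simple $Y$,
\[
S_{V,Y}=S_{V,V}\dim Y,\qquad S_{V,Y}+S_{M,Y}=S_{V,V}\dim U\sum_g[U^g:Y],
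\]
the second formula being~\cite[Theorem~4.1]{KO}. Comparison with~\eqref{eq:SU} gives $S_{V,V}\dim U=N^{-1/2}$.

Let $n_Y$ be the dimension of the space of weight $h_*$ in $Y$. Then $n_M=1$. Any other simple $Y$ with $n_Y>0$ occurs in no $U^g$, so $F(Y)$ is a multiple of $\rho$. Proposition~\ref{prop:char} therefore reads
\begin{equation}\label{eq:last}
\frac1{1+\varepsilon^6}=\frac{\sum_Yn_Y\dim Y}{\dim U}=\frac{1+(m+k)d'}{2+md'}
\end{equation}
for an integer $k\ge0$.

If $d'=d$, the right side is at least $\frac12$, which is impossible. So $d'=-N/d$. Put $\delta=d^2/N$. Then $1+md'=\delta^{-1}$ and $d'=-d/\delta$, so the right side of~\eqref{eq:last} is
\[
\frac{1-kd}{1+\delta}.
\]
It is positive and $d>1$, so $k=0$ and $\delta=\varepsilon^6$. Hence $d=\sqrt N\,\varepsilon^3$, and by~\eqref{eq:cube}
\[
mN=d-N/d=\sqrt N\,(\varepsilon^3-\varepsilon^{-3})=N(N+3).
\]

Finally, $d$ is irrational because the unit $\delta>1$ is. So some Galois automorphism sends $d'$ to $d$. The corresponding conjugate of $\cN$ has positive dimensions and is pseudo-unitary.
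\end{proof}

\section{A conjecture for short cycles}\label{sec:conj}

The hypothesis $r\ge5$ enters through Lemma~\ref{lem:van}, which needs several nodes to remove the obstructions. The character computation of \S\ref{sec:chars} makes sense for $r=1$ and $r=3$ as well, and $r=1$ gives $a=a_1$.

\begin{conjecture}
For every odd $a\ge3$ there is a unitary near-group category with $|G|=3a^2-4$ and multiplicity $3a^2-1$.
\end{conjecture}

The first case is $G=\Z_{23}$ with multiplicity $26$. Theorem~\ref{thm:main} proves the conjecture, with pseudo-unitary in place of unitary, for the odd values of $a$ given by~\eqref{eq:a}.

\end{document}
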